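\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\D{{\mathcal D}}
\def\e{{\rm e}}
\def\fb{{\mathsf b}}
\def\x{{\mathsf x}}
\def\y{{\mathsf y}}
\def\Pf{\noindent\emph{Proof:} }
\def\QED{ {\bf Q.E.D}\par\vskip 4pt}

\title{Theta functions, $q$-Painlev\'e equations and\\ spectral determinants of quantum mirror curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Fredholm determinants obtained by quantizing the mirror curves of local $\P^2$ and local $\P^1\times\P^1$. Their kernels are integrable in the sense of Its, Izergin, Korepin and Slavnov. For local $\P^2$ at $\hbar=2\pi$ we solve the associated Riemann--Hilbert problem on an elliptic curve and prove the theta function formula conjectured by Grassi, Hatsuda and Mari\~no, including its constant factor. For local $\P^1\times\P^1$ we prove, for every $\hbar>0$, the $q$-Painlev\'e equation conjectured by Bonelli, Grassi and Tanzini.
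\end{abstract}

\section{Introduction}

Let $\x,\y$ be the position and momentum operators on $L^2(\R)$, with $[\x,\y]=i\hbar$. The operator
$$
\mathsf O=\e^{\x}+\e^{\y}+\e^{-\x-\y}
$$
is the quantized mirror curve of local $\P^2$, the canonical bundle of the projective plane. Its inverse $\rho$ is positive and of trace class \cite{KM}, so the \emph{spectral determinant}
$$
\Xi(\kappa):=\det(1+\kappa\rho)
$$
is an entire function. In 2014 Grassi, Hatsuda and Mari\~no \cite{GHM} conjectured an exact expression for such determinants in terms of the enumerative invariants of the underlying threefold. This is known as the topological string/spectral theory correspondence. At $\hbar=2\pi$, which they call the maximally supersymmetric case, their prediction is a closed formula. Our main purpose is to prove it for local $\P^2$.

Some notation is needed to state the formula. We put $\omega:=\e^{2\pi i/3}$ and $\Delta:=\kappa^3-27$, and a prime on a function of $\kappa$ denotes its derivative. Let $\Lambda_\kappa$ be the period lattice of $dx/y$ on the curve $y^2=4x^3-g_2x-g_3$, where
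\begin{equation}\label{g23}
g_2=\frac{\kappa(\kappa^3-24)}{12},\qquad g_3=-\frac{\kappa^6-36\kappa^3+216}{216},\qquad g_2^3-27g_3^2=\Delta .
\end{equation}
For $\kappa=\e^\mu$ with $|\kappa|>3$ define
$$
\varpi:=\sum_{n\ge0}\frac{(3n)!}{(n!)^3}\kappa^{-3n-1},\qquad
t:=3\mu-\sum_{n\ge1}\frac{(3n)!}{n\,(n!)^3}\kappa^{-3n},
$$
so that $t'=3\varpi$. Then $\Lambda_\kappa=2\pi i\varpi(\Z+\tau\Z)$ with $\tau=\frac{9i\mu}{2\pi}+O(\kappa^{-3})$, see Appendix \ref{AP}. The genus zero free energy is determined by
$$
F_{tt}=\frac{2\pi\tau}{9i},\qquad F=\frac{t^3}{18}-3\e^{-t}-\frac{45}{8}\e^{-2t}-\cdots .
$$
Finally, with branches that are real for $\kappa>3$, set
$$
J_0:=\frac1{4\pi^2}\Big(F-tF_t+\frac{t^2}2F_{tt}\Big),\qquad \xi:=\frac{3}{4\pi^2}(tF_{tt}-F_t),
$$
$$
J(\mu):=\frac{\log3}6-\frac{\zeta(3)}{3\pi^2}+J_0-\frac12\log\varpi-\frac18\log\Delta .
$$
The last two terms of $J$ are the sum of the ordinary and the Nekrasov--Shatashvili free energies in genus one. As in \cite{GHM}, we use these expressions in terms of periods; their enumerative meaning plays no role in the proofs. The conjecture is that, for $\hbar=2\pi$,
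\begin{equation}\label{conj}
\Xi(\kappa)=\sum_{n\in\Z}\e^{J(\mu+2\pi in)}=\e^{J(\mu)}\,\vartheta_3\Big(\xi-\frac38\,\Big|\,\tau\Big).
\end{equation}
The second equality is elementary: under $\mu\mapsto\mu+2\pi in$ the function $J$ increases by $\pi i\tau n^2+2\pi in(\xi+\frac18)-3\pi in^3$.

Formula \eqref{conj} has been tested against numerical eigenvalues and exact traces \cite{GHM,KM,OZ}. Weyl asymptotics for operators of this type were proved in \cite{LST}, eigenfunctions were studied in \cite{KS,MZ}, and a four-dimensional limit of the correspondence was established in \cite{BGT1}. The closest work is that of Doran, Kerr and Sinha Babu \cite{DKS}. They interpreted the conjectured quantization condition at $\hbar=2\pi$ through the regulator of a $K_2$ class and related its solutions to the spectrum. To our knowledge, the identity \eqref{conj} for the determinant itself has not been proved before.

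Our approach comes from Cafasso and de la Iglesia \cite{CdlI}, see also \cite{BC}. They conjugate an operator by the Fourier transform to obtain a Cauchy kernel acting between contours, which is integrable in the sense of Its, Izergin, Korepin and Slavnov (IIKS) \cite{IIKS}. The determinant is then governed by a matrix Riemann--Hilbert problem, whose Lax pair yields a Painlev\'e equation. In Section \ref{SEC2} we put two mirror curve operators in this form. For local $\P^2$ the result is a $3\times3$ problem with a rational jump.

In Section \ref{SEC3} we diagonalize this jump on the mirror curve, which locates the zeros of $\Xi$. We then write the right hand side of \eqref{conj} as a Weierstrass $\sigma$-function evaluated at a classical phase space integral. In that form it is seen to be entire of order zero, and Hadamard's theorem gives \eqref{conj}. The result is Theorem \ref{main}.

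Section \ref{SEC4} concerns local $\P^1\times\P^1$ with arbitrary $\hbar$. A discrete Lax equation gives the $q$-Painlev\'e relation conjectured in \cite{BGT2}, see Theorem \ref{qP}. We do not prove the analogue of \eqref{conj} for general $\hbar$.

\section{Mirror curve operators and related integrable kernels}\label{SEC2}

Let $\Phi_\fb$, $\fb>0$, be Faddeev's quantum dilogarithm. It has no zeros or poles for $|\mathrm{Im}\,x|<(\fb+\fb^{-1})/2$. In horizontal strips it tends to $1$ as $\mathrm{Re}\,x\to-\infty$ and is asymptotic to a constant multiple of $\e^{i\pi x^2}$ as $\mathrm{Re}\,x\to+\infty$. It satisfies
\begin{equation}\label{Fad}
\Phi_\fb\Big(x-\frac i{2\fb}\Big)=(1+\e^{2\pi x/\fb})\,\Phi_\fb\Big(x+\frac i{2\fb}\Big).
\end{equation}
In both examples the inverse operator is a Fourier multiplier placed between two multiplication operators. In the variable $z=\e^{2\pi x/\fb}$ the multiplier becomes a Cauchy kernel between two rays.

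\subsection{The first example: local $\P^2$}

Let $\hbar=2\pi\fb^2/3$. Kashaev and Mari\~no \cite{KM} proved that $\rho$ is unitarily equivalent to the operator on $L^2(\R)$ with kernel
$$
\frac{\sqrt{V(x)V(y)}}{2\fb\cosh\big(\pi(x-y)/\fb+i\pi/6\big)},\qquad
V(x)=\e^{2\pi\fb x/3}\,\frac{\Phi_\fb(x+i\fb/3)}{\Phi_\fb(x-i\fb/3)}.
$$
From here to the end of Section \ref{SEC3} we take $\hbar=2\pi$. Then $\fb/3=1/\fb$, and two applications of \eqref{Fad} make $V$ rational in $z$. Thus $\rho$ is unitarily equivalent to the operator $K$ on $L^2(\R_+,dz)$ with kernel
\begin{equation}\label{K}
K(z,s)=\frac{\e^{i\pi/6}}{2\pi}\,\frac{\sqrt{V(z)V(s)}}{s-\omega^2z},\qquad V(z)=\frac z{1+z+z^2}.
\end{equation}
In particular
\begin{equation}\label{trace}
\Xi'(0)=\mathrm{Tr}\,\rho=\frac1{2\pi\sqrt3}\int_0^\infty\frac{dz}{1+z+z^2}=\frac19 .
\end{equation}
Since $(s-\omega^2z)^{-1}=(s^2+\omega^2zs+\omega z^2)/(s^3-z^3)$, the kernel is of IIKS type in the variable $X=z^3$. We state its homogeneous Riemann--Hilbert problem with the jump rotated to $X<0$. Let $\Sigma:=\{z\neq0:|\arg z|\le\pi/3\}$.

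\begin{problem}\label{RH}
Find a row vector $\mathbf C=(C_0,C_1,C_2)$, continuous on $\Sigma$ and holomorphic in its interior, such that $\mathbf C(z)=O\big((1+|z|)^{-1}\big)$ and
$$
\mathbf C(\omega z)=\mathbf C(z)\begin{pmatrix}0&0&1\\1&0&0\\0&1&\kappa\omega V(z)\end{pmatrix},\qquad \arg z=-\frac\pi3 .
$$
\end{problem}

\begin{theorem}\label{TH1}
For every $\kappa\in\C$, the solutions of Problem \ref{RH} form a vector space isomorphic to $\ker(1+\kappa\rho)$.
\end{theorem}

\Pf For $f\in L^2(\R_+)$ put $\phi:=\sqrt Vf$ and
$$
C(z):=\frac1{2\pi i}\int_0^\infty\frac{\phi(s)\,ds}{s-z},\qquad0<\arg z<2\pi .
$$
The equation $(1+\kappa K)f=0$ reads
\begin{equation}\label{phieq}
\phi(z)=-\kappa\omega V(z)\,C(\e^{4\pi i/3}z),\qquad z>0 .
\end{equation}
Suppose it holds. By the Cauchy--Schwarz inequality, in closed subsectors,
$$|C(z)|^2\le c\,\frac{1+|\log|z||}{(1+|z|)^{2}}.$$
So \eqref{phieq} continues $\phi$ to $|\arg z|<2\pi/3$. Moreover $(1+|z|^{-1})\phi(z)$ is integrable along rays, uniformly for $|\arg z|\le\pi/2$. Rotating the path of integration, we continue $C$ to $-\pi/3\le\arg z\le7\pi/3$, where it is $O((1+|z|)^{-1})$. The residue theorem gives $C(z)-C(\e^{2\pi i}z)=\phi(z)$ on $\Sigma$. Therefore $C_j(z):=C(\e^{2\pi ij/3}z)$ solves Problem \ref{RH}.

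Conversely, take a solution. The first two jump conditions glue its components into one function $C$ on $-\pi/3\le\arg z\le5\pi/3$. The third shows that $C(\e^{2\pi i}z):=C_0(z)+\kappa\omega V(z)C_2(z)$, $z\in\Sigma$, continues it further. By Cauchy's formula in the plane cut along $\R_+$, $C$ is the Cauchy transform of $\phi:=-\kappa\omega VC_2$. Then $f:=\phi/\sqrt V$ belongs to $L^2(\R_+)$ and satisfies \eqref{phieq}. The two constructions are inverse to each other. \QED

\subsection{The second example: local $\P^1\times\P^1$}\label{SEC22}

For $m>0$ let $\rho_m$ be the inverse of $\e^\x+m\e^{-\x}+\e^\y+\e^{-\y}$. Now write $\hbar=\pi\fb^2$ and $m=\e^{4\pi\fb d}$. Kashaev, Mari\~no and Zakany \cite{KMZ} proved that $\rho_m$ is of trace class and unitarily equivalent to the operator with kernel
$$
\frac{\e^{-\pi\fb d}\sqrt{V_d(x)V_d(y)}}{2\fb\cosh\big(\pi(x-y)/\fb\big)},
$$
where
$$
V_d(x)=W(x-d)W(x+d),\qquad W(x)=\e^{\pi\fb x/2}\,\frac{\Phi_\fb(x+i\fb/4)}{\Phi_\fb(x-i\fb/4)}.
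$$
For a continuous function $U$ on $\R_+$ with $\int|U|\,dz/z<\infty$, define
\begin{equation}\label{DU}
D(U):=\sum_{N\ge0}\frac1{N!}\int_{\R_+^N}\det\Big[\frac1{2\pi(z_j+z_k)}\Big]_{j,k=1}^N\prod_{j=1}^NU(z_j)\,dz_j .
\end{equation}
This is the classical Fredholm determinant of the bounded kernel $s/(2\pi(z+s))$ with respect to the finite measure $U(s)ds/s$. It is of IIKS type in the variable $z^2$. Regarding $V_d$ as a function of $z=\e^{2\pi x/\fb}$, we have
\begin{equation}\label{XiF0}
\Xi(\kappa,m):=\det(1+\kappa\rho_m)=D(\kappa\e^{-\pi\fb d}V_d).
\end{equation}
The function $W$ is holomorphic and exponentially decaying in the strip $|\mathrm{Im}\,x|<\fb/4+1/(2\fb)$. Hence \eqref{XiF0} continues $\Xi(\kappa,m)$ analytically to $|\arg m|<2\pi+\hbar$.

\section{The spectral determinant of local $\P^2$}\label{SEC3}

For $\kappa\in\C\setminus[3,\infty)$ define
\begin{equation}\label{h}
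h(\kappa):=\iint_{\R^2}\frac{dx\,dy}{\e^x+\e^y+\e^{-x-y}-\kappa},\qquad\nu:=\frac h{2\pi i},
\end{equation}
\begin{equation}\label{T}
T(\kappa):=\sigma(\nu;g_2,g_3)\,\exp\Big(\frac{\Delta hh'+\kappa^2h^2/4}{72\pi^2}+\frac1{8\pi^2}\int_0^\kappa h\Big).
\end{equation}
The Weierstrass function $\sigma$ is entire in its three arguments, so $T$ is holomorphic on $\C\setminus[3,\infty)$.

\begin{theorem}\label{main}
Let $\hbar=2\pi$. Then $\Xi(\kappa)=i\,3^{1/6}\,T(\kappa)$ on $\C\setminus[3,\infty)$, and the formula \eqref{conj} holds for all $|\kappa|>3$.
\end{theorem}

The proof occupies the next three subsections.

\subsection{Solution of the Riemann--Hilbert problem}

Let $\D$ be the star-shaped domain obtained by removing from $\C$ the three rays $\omega^j[3,\infty)$. The reduction below to a scalar problem on a Riemann surface is a classical technique, see \cite{Zv}. The quantity $\nu$ is a regulator integral of the kind considered in \cite{DKS}.

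\begin{prop}\label{zeros}
For $\kappa\in\D$, the space of solutions of Problem \ref{RH} has dimension one if $\nu(\kappa)\in\Lambda_\kappa$, and dimension zero otherwise.
\end{prop}

\Pf \emph{Step 1: the curve.} Let $\mathcal E$ be the projective closure of
$$
G(w,X):=w^3+\kappa Xw-X(1-X)=0 .
$$
The substitution $x=\kappa^2/12-w$, $y=2X+\kappa w-1$ turns it into the smooth curve with invariants \eqref{g23}, and $dx/y=dX/G_w$. Let $u\in\C/\Lambda_\kappa$ be the coordinate with $du=dX/G_w$. The function $X$ has degree three, with a triple zero at $P_0=(0,0)$ and a triple pole at the point $P_\infty$ at infinity.

For $X=-r^3<0$ we have
\begin{equation}\label{Gr}
\frac{G}{wr^3}=\frac1w+\frac{r^3}w+\frac{w^2}{r^3}-\kappa .
\end{equation}
The first three terms have product one. If $w\in\omega^j\R_+$, their sum lies in $\omega^{2j}[3,\infty)$. So for $\kappa\in\D$ no root $w$ lies on the three rays $\omega^j\R_+$. At $\kappa=0$ the roots have arguments $\pi/3,\pi,5\pi/3$. By continuity, each of the three sectors between the rays contains exactly one root for every $\kappa\in\D$.

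It follows that $\Gamma:=\{X<0\}\subset\mathcal E$ consists of three disjoint smooth arcs, which we orient from $P_\infty$ to $P_0$. We choose $\arg w\in(0,2\pi)$ on $\Gamma$. As $w^3\sim X$ at $P_0$ and $w^3\sim-X^2$ at $P_\infty$, the three values of $\arg w$ tend to $\pi/3,\pi,5\pi/3$ at both ends.

\emph{Step 2: diagonalization.} On $\mathcal E\setminus\overline\Gamma$ let $z=X^{1/3}\in\Sigma$, and put
$$
\alpha:=\frac{\omega^2z(1-\omega z)}w,\qquad\beta:=\frac{z(1-\omega^2z)}w,\qquad\gamma:=\frac{\omega z(1-z)}w .
$$
The substitution $z\mapsto\omega z$ permutes these expressions cyclically, and the equation $G=0$ is equivalent to $\alpha\beta\gamma=1+\kappa\omega V\alpha\beta$. To a vector $\mathbf C$ we associate
$$
\psi:=C_0+\frac{C_1}\alpha+\gamma\,C_2
=C_0+\frac{w\,C_1}{\omega^2z(1-\omega z)}+\frac{\omega(w^2+\kappa X)\,C_2}{z^2(1+z+z^2)} .
$$
The denominators do not vanish on $\Sigma$. Since $\mathcal E$ is smooth and $G$ is monic in $w$, every holomorphic function on $\mathcal E\setminus\overline\Gamma$ is uniquely a combination of $1,w,w^2$ with coefficients holomorphic in $X$. So $\mathbf C\mapsto\psi$ is a bijection between holomorphic vectors and holomorphic functions.

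The three values of $(1,1/\alpha,\gamma)$ over a given $z$ form a matrix which is invertible on the boundary rays of $\Sigma$. As $z\to0$ or $z\to\infty$ it tends, up to the order of its rows and to unimodular factors, to $(\omega^{jk})_{j,k=0}^2$. Thus $\mathbf C$ and $\psi$ have the same boundary regularity and the same size at the two ends.

If $\mathbf C$ satisfies the jump condition, then for $\arg z=-\pi/3$
$$
\psi(\omega z,w)=C_1+\frac{C_2}\beta+\alpha(C_0+\kappa\omega VC_2)=\alpha\,\psi(z,w).
$$
The converse holds because the three values of $\psi$ determine $\mathbf C$. Problem \ref{RH} is therefore equivalent to
\begin{equation}\label{scalar}
\psi_+=\alpha\psi_-\ \text{ on }\Gamma,\qquad\psi=O(1)\ \text{ at }P_0,\qquad\psi=O(|u-u(P_\infty)|)\ \text{ at }P_\infty .
\end{equation}
Here $+$ is the left side of $\Gamma$, and $\alpha$ is evaluated at $z=r\e^{-i\pi/3}$.

\emph{Step 3: the scalar problem.} On $\Gamma$ take
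$$
\log\alpha=i\pi+\log r+\log(1-r\e^{i\pi/3})-\log w ,
$$
with the principal branch in the third term. This function is H\"older continuous on each closed arc, with purely imaginary limits at the ends. The three limits add up to $0$ at $P_0$ and to $-2\pi i$ at $P_\infty$. Lift the arcs to $\C$ and, with $\zeta$ the Weierstrass function, set
$$
\chi(u):=\frac1{2\pi i}\int_\Gamma\log\alpha(v)\,\zeta(v-u)\,dv,\qquad c:=\frac1{2\pi i}\int_\Gamma\log\alpha\,du .
$$
Then $\e^\chi$ has the jump \eqref{scalar} on all translates of the arcs, and $\chi(u+a)=\chi(u)-\eta_ac$ for $a\in\Lambda_\kappa$. By the behaviour of Cauchy integrals at endpoints \cite{Mu}, $|\e^\chi|$ is comparable to $1$ near $P_0$ and to $|u-u(P_\infty)|$ near $P_\infty$.

So the solutions of \eqref{scalar} are the products $\e^\chi g$, with $g$ entire and $g(u+a)=\e^{\eta_ac}g(u)$. If $g\neq0$, the argument principle shows that it has no zeros. Then $g'/g$ is an entire elliptic function, hence a constant $\lambda$, and $\lambda a-\eta_ac\in2\pi i\Z$ for all $a\in\Lambda_\kappa$. By Legendre's relation such a $\lambda$ exists exactly when $c\in\Lambda_\kappa$, and it is then unique.

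\emph{Step 4: the value of $c$.} The sum of $1/G_w$ over the three roots vanishes. Hence only the term $-\log w$ contributes to $c$. Integration around a keyhole contour gives
$$\sum_{G=0}\frac{\log w}{G_w}=-\int_0^\infty\frac{dw}G,\qquad\text{so}\qquad
c=\frac1{2\pi i}\int_{-\infty}^0dX\int_0^\infty\frac{dw}{G(w,X)} .
$$
By \eqref{Gr}, the change of variables $\e^x=1/w$, $\e^y=-X/w$ gives $c=\nu$. \QED

\subsection{From the $\sigma$-function to the free energies}

Dirichlet's integral gives
$$\iint_{\R^2}(\e^x+\e^y+\e^{-x-y})^{-s}dx\,dy=\frac{\Gamma(s/3)^3}{3\Gamma(s)},\qquad\mathrm{Re}\,s>0.$$
Consequently, for $|\kappa|<3$ and for $|\arg(-\kappa)|<\pi$ respectively,
\begin{equation}\label{MB}
h=\sum_{n\ge0}\frac{\Gamma(\frac{n+1}3)^3}{3\,n!}\kappa^n,\qquad
h=\frac1{6\pi i}\int_{\frac12+i\R}\Gamma(s/3)^3\,\Gamma(1-s)(-\kappa)^{s-1}ds .
\end{equation}
The series shows that
\begin{equation}\label{inh}
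(\Delta h')'+\kappa h=-9 .
\end{equation}
At $s=0$ we have
$$\frac13\Gamma(s/3)^3\Gamma(1-s)=\frac9{s^{3}}\Big(1+\frac{\pi^2}9s^2+\frac{8\zeta(3)}{27}s^3+\cdots\Big).$$
Put $L:=\log(-\kappa)$ and move the contour to $\mathrm{Re}\,s=-1/2$. As $\kappa\to\infty$ along a ray other than $\R_+$,
\begin{equation}\label{hinf}
-\kappa h=\frac92L^2+\pi^2+o(1),\qquad-\int_0^\kappa h=\frac32L^3+\pi^2L+\frac83\zeta(3)+o(1).
\end{equation}

Let $a,b$ be any local basis of $\Lambda_\kappa$ with $\tau=b/a$ in the upper half plane. Define functions $R,S$ by
$$
\nu=Rb-Sa,\qquad\nu'=Rb'-Sa' .
$$
Variation of constants in \eqref{inh}, using \eqref{PF}, gives
\begin{equation}\label{RS}
R'=-\frac a{4\pi^2},\qquad S'=-\frac b{4\pi^2}=\tau R',\qquad(\nu/a)'=R\tau' .
\end{equation}

\begin{lemma}\label{theta}
In any such basis,
\begin{equation}\label{Ttheta}
T=\frac a{2\pi\eta(\tau)^3}\,\vartheta_1\Big(\frac\nu a\,\Big|\,\tau\Big)\,\e^{Y},\qquad Y:=\frac{\pi iR\nu}a+\frac1{8\pi^2}\int_0^\kappa h ,
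\end{equation}
and $dY=\pi iR^2d\tau$.
\end{lemma}

\Pf Put $\tilde\eta:=R\eta_b-S\eta_a$. By \eqref{PF}, $\tilde\eta=(\Delta\nu'+\kappa^2\nu/4)/9$. So the first term in the exponent of \eqref{T} equals $-\nu\tilde\eta/2$. Legendre's relation gives $\tilde\eta=(\eta_a\nu-2\pi iR)/a$, and \eqref{Ttheta} follows from \eqref{sig}. Finally, by \eqref{RS},
$$Y'=\pi iR^2\tau'-\frac{\pi i\nu}{4\pi^2}+\frac h{8\pi^2}=\pi iR^2\tau'.$$
\QED

The product $\sigma(\nu)\e^{-\nu\tilde\eta/2}$ appearing here is the classical Klein form \cite{KL}.

\begin{prop}\label{match}
For $|\kappa|>3$, $\kappa\notin(3,\infty)$, we have
$$
i\,3^{1/6}\,T(\kappa)=\e^{J(\mu)}\,\vartheta_3\big(\xi-\tfrac38\,\big|\,\tau\big).
$$
\end{prop}

\Pf The right hand side is single-valued on $|\kappa|>3$, being the sum in \eqref{conj}. So it suffices to take $\mathrm{Im}\,\kappa>0$, where $L=\mu-i\pi$.

Choose $a=2\pi i\varpi$ and $b=a\tau$ as in the introduction. Integrating \eqref{RS},
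$$
R=\frac t{6\pi i}+R_0,\qquad S=\frac{3F_t}{4\pi^2}+S_0,\qquad\frac\nu a=\xi+R_0\tau-S_0
$$
for some constants $R_0,S_0$. By \eqref{hinf},
$$\frac\nu a=\frac{9\mu^2}{8\pi^2}-\frac{9i\mu}{4\pi}-\frac78+o(1).$$
Since $\xi=9\mu^2/(8\pi^2)+o(1)$, we find $R_0=-\frac12$ and $S_0=\frac78$. That is,
$$
\frac\nu a=v-\frac12-\frac\tau2,\qquad v:=\xi-\frac38 .
$$
By \eqref{sig}, $a/(2\pi\eta^3)=i\varpi^{-1/2}\Delta^{-1/8}$. So \eqref{Ttheta} and \eqref{shift} give
$$
T=-i\,\varpi^{-1/2}\Delta^{-1/8}\,\e^{J_0+H}\,\vartheta_3(v|\tau),\qquad H:=\pi i\Big(v-\frac\tau4\Big)+Y-J_0 .
$$
We have $dv=(R+\frac12)d\tau$ and $dJ_0=t^2dF_{tt}/(8\pi^2)=\pi i(R+\frac12)^2d\tau$. Hence $dH=0$ by Lemma \ref{theta}.

As $\kappa\to\infty$, each term of $H$ is a polynomial in $\mu$ up to $o(1)$. So $H$ is the sum of the constant coefficients of these polynomials. The constant coefficients of $v$, $\tau$, $J_0$, $R$, $\nu/a$ are $-\frac38$, $0$, $0$, $-\frac12$, $-\frac78$. By \eqref{hinf}, that of $\int_0^\kappa h$ is $-\frac{i\pi^3}2-\frac83\zeta(3)$. Therefore
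$$
H=-\frac{3\pi i}8+\frac{7\pi i}{16}-\frac{\pi i}{16}-\frac{\zeta(3)}{3\pi^2}=-\frac{\zeta(3)}{3\pi^2},
$$
which is the claim. \QED

\begin{prop}\label{entire}
The function $T$ extends to an entire function of order zero, which has no zeros on $[3,\infty)$.
\end{prop}

\Pf Proposition \ref{match} extends $T$ holomorphically to $\C\setminus\{3\}$. For $\kappa>3$, $J$ and $\xi$ are real and $\tau$ is purely imaginary, so $\e^J\vartheta_3>0$. For large $|\kappa|$ and $|\mathrm{Im}\,\mu|\le\pi$ we have $J=O(|\mu|^3)$, $\mathrm{Im}\,\xi=O(|\mu|)$ and $\mathrm{Im}\,\tau\ge1$. Hence $\log|T|\le c\log^3|\kappa|$.

It remains to study the point $\kappa=3$. In a small disc around it, cut along $[3,\infty)$, use the basis \eqref{coni}. By \eqref{RS}, $R$ is holomorphic at $3$ and $S$ has a finite limit there.

The denominator in \eqref{h} equals $3-\kappa+x^2+xy+y^2+\cdots$ near its minimum. So $h\sim-\frac{2\pi}{\sqrt3}\log(3-\kappa)$ as $\kappa\uparrow3$. Thus $\nu/a\sim-\tau$, which means that $R(3)=-1$. It follows that
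$$
v:=\frac\nu a+\tau=(R+1)\tau-S
$$
has a finite limit $v_0$ at $\kappa=3$. For real $\kappa<3$ the ratio $\nu/a$ is purely imaginary and $\e^{2\pi i\tau}<0$. Hence $\mathrm{Re}\,v_0\in\frac12+\Z$.

By Lemma \ref{theta}, \eqref{shift} and $dv=(R+1)d\tau$, the function $T$ is a nonzero constant multiple of
$$
a\,\frac{\vartheta_1(v|\tau)}{\eta(\tau)^3}\,\exp\Big(\pi i\int(R+1)^2d\tau\Big).
$$
The integrand is holomorphic at $3$, and $\vartheta_1(v|\tau)/\eta^3\to2\sin\pi v_0\neq0$. So $T$ has a finite nonzero limit at $3$. \QED

\subsection{End of the proof}

\begin{lemma}\label{origin}
We have $T(0)=-i\,3^{-1/6}$ and $T'(0)/T(0)=1/9$.
\end{lemma}

\Pf At $\kappa=0$ we have $g_2=0$, $g_3=-1$, $g_2'=-2$ and $g_3'=0$. Let $a_0,\eta_0$ be as in \eqref{equi}. By \eqref{MB} and $\Gamma(\frac13)\Gamma(\frac23)=2\pi/\sqrt3$,
$$
u:=\nu(0)=\frac{a_0}3,\qquad\nu'(0)=-\frac{\eta_0}9,\qquad h''(0)=\frac13 .
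$$
The value of $\wp$ at a point of order three is a root of $x(x^3-g_3)$. Since $\wp$ is negative on the imaginary axis, $\wp(u)=-1$ and $\wp_u(u)^2=-3$. Because $2u=a_0-u$, the duplication formulas \eqref{dup} become
$$
\sigma(u)^3\e^{-\eta_0u/2}=-\frac1{\wp_u(u)},\qquad\Big(\zeta(u)-\frac{\eta_0}3\Big)^2=\frac{\wp(u)}3=-\frac13 .
$$
Now $T(0)=\sigma(u)\e^{-\eta_0u/6}$, so $|T(0)|=3^{-1/6}$. The point $u$ lies on the negative imaginary axis, $\sigma(u)/u>0$, and $\eta_0u$ is real. This gives the first claim.

The derivative at $0$ of the exponent in \eqref{T} is
$$
-\frac{27(h'^2+hh'')}{72\pi^2}+\frac h{8\pi^2}=\frac32\nu'(0)^2 .
$$
By \eqref{heat}, at $\kappa=0$ we have $g_2'\,\partial_{g_2}\log\sigma=\sigma_{uu}/(6\sigma)=(\zeta^2-\wp)/6$. Hence
$$
\frac{T'(0)}{T(0)}=\zeta\nu'+\frac{\zeta^2-\wp}6+\frac32\nu'^2=\frac{(\zeta+3\nu')^2-\wp}6=\frac{-\frac13+1}6=\frac19 .
$$
\QED

\noindent\emph{Proof of Theorem \ref{main}:}
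Since $\rho$ is positive and of trace class, $\Xi(\kappa)=\prod_n(1+\kappa/E_n)$, where $E_n>0$ are the eigenvalues of $\mathsf O$. The points $-E_n$ lie in $\D$. In $\D$ the function $T$ vanishes exactly when $\nu\in\Lambda_\kappa$. So, by Theorem \ref{TH1} and Proposition \ref{zeros}, the zeros of $\Xi$ are simple, and $\Xi$ and $T$ have the same zero set in $\D$.

By Proposition \ref{entire} and Hadamard's factorization theorem,
$$
\frac{T(\kappa)}{T(0)}=\Xi(\kappa)\prod_j\Big(1-\frac\kappa{\kappa_j}\Big),\qquad\sum_j\frac1{|\kappa_j|}<\infty ,
$$
where the $\kappa_j$ are the remaining zeros of $T$, counted with multiplicity. A point $\kappa_j\in\D$ is a zero of $\Xi$, so it is negative. A point $\kappa_j\notin\D$ lies on one of the rays $\omega^{\pm1}[3,\infty)$, by Proposition \ref{entire}. In both cases $\mathrm{Re}(-1/\kappa_j)>0$.

On the other hand, \eqref{trace} and Lemma \ref{origin} give
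$$
\sum_j\Big(-\frac1{\kappa_j}\Big)=\frac{T'(0)}{T(0)}-\Xi'(0)=0 .
$$
So there are no points $\kappa_j$, and $\Xi=T/T(0)=i3^{1/6}T$. Formula \eqref{conj} follows from Proposition \ref{match} and continuity. \QED

\begin{cor}
Let $\hbar=2\pi$. The spectrum of $\mathsf O$ is simple. It consists exactly of the numbers $E>3$ for which
$$
\iint_{\R^2}\frac{dx\,dy}{E+\e^x+\e^y+\e^{-x-y}}\ \Big/\iint_{[0,2\pi]^2}\frac{dx\,dy}{E+\e^{ix}+\e^{iy}+\e^{-ix-iy}}
$$
is an integer. For every $N\ge0$ and $\mu_0>\log3$, the coefficient of $\kappa^N$ in $\Xi$ equals
$$
\frac1{2\pi i}\int_{\mu_0+i\R}\e^{J(\mu)-N\mu}d\mu .
$$
\end{cor}

\Pf By \eqref{trace} all eigenvalues exceed $9$. At $\kappa=-E<-3$, both $\nu$ and the primitive period $a=2\pi i\varpi$ are purely imaginary. So $\nu\in\Lambda_\kappa$ if and only if $\nu/a\in\Z$, and $\nu/a$ is the displayed ratio. For the last statement, insert the uniformly convergent sum \eqref{conj} into Cauchy's formula on $|\kappa|=\e^{\mu_0}$ and unfold the integral. \QED

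\section{Local $\P^1\times\P^1$ and $q$-Painlev\'e III}\label{SEC4}

We return to the determinant \eqref{XiF0}, with arbitrary $\hbar$. The following relation is, in our normalization, the one conjectured by Bonelli, Grassi and Tanzini \cite{BGT2}. Related functional equations were proposed in \cite{GHM2}.

\begin{theorem}\label{qP}
For all $\hbar>0$, $m>0$ and $\kappa\in\C$,
\begin{equation}\label{bil}
(1+m^{\pi/\hbar})\,\Xi(\kappa,\e^{2\pi i}m)\,\Xi(\kappa,\e^{-2\pi i}m)=\Xi(\kappa,m)^2+m^{\pi/\hbar}\,\Xi(-\kappa,m)^2 .
\end{equation}
\end{theorem}

Put $Z=m^{2\pi/\hbar}$, $q=\e^{4\pi^2i/\hbar}$ and $g=Z^{1/2}\Xi(-\kappa,m)^2/\Xi(\kappa,m)^2$. Then \eqref{bil}, applied to $\pm\kappa$, gives the $q$-Painlev\'e III equation of surface type $A_7^{(1)\prime}$ (compare \cite{BS}):
$$
g(qZ)\,g(q^{-1}Z)=\Big(\frac{g+Z}{g+1}\Big)^2 .
$$

We need a version of Hirota's discrete sine-Gordon equation \cite{Hi} for the determinants \eqref{DU}. Identities of this kind are standard in soliton theory; see \cite{TW} for the continuous flows. We include a proof.

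\begin{lemma}\label{Fay}
Let $c_1,c_2\in\C\setminus(-\infty,0]$ and $r_j(z):=(z-c_j)/(z+c_j)$. Then
$$
(c_1+c_2)D(Ur_1)D(-Ur_2)=c_1D(Ur_1r_2)D(-U)+c_2D(-Ur_1r_2)D(U).
$$
\end{lemma}

\Pf Both sides are entire in a scalar factor of $U$ and continuous in $c_1,c_2$. So we may assume that $\int|U|dz/z$ is small and that $c_1\neq c_2$. Let $f_\pm$ be the unique solutions, bounded on $\R_+$, of
\begin{equation}\label{fpm}
f_\pm(c)=1\pm\frac1{2\pi}\int_0^\infty\frac{U(z)f_\pm(z)}{z+c}\,dz,\qquad c\in\C\setminus(-\infty,0].
\end{equation}
These are the integral equations of the IIKS Riemann--Hilbert problem. In the identity
$$
\frac{r_j(z)}{z+s}=\frac{s+c_j}{z+c_j}\Big(\frac1{s+c_j}-\frac1{z+s}\Big)
$$
the prefactor cancels from the determinants in \eqref{DU}. What remains is a rank one perturbation of the kernel for $-U$. Hence
\begin{equation}\label{rank1}
D(\pm Ur_j)=D(\mp U)\,f_\pm(c_j).
\end{equation}
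Let $\tilde f_\pm$ solve \eqref{fpm} with $Ur_1$ in place of $U$, and put $p_\pm:=f_\pm(c_1)$. We claim the discrete Lax equation
\begin{equation}\label{Lax}
p_\mp\,\tilde f_\pm(c)=\frac{c\,p_\mp f_\pm(c)-c_1p_\pm f_\mp(c)}{c-c_1}.
\end{equation}
Call the right hand side $B_\pm(c)$. It is regular at $c_1$ and bounded on $\R_+$. Partial fractions and \eqref{fpm} give
\begin{align*}
\pm\frac1{2\pi}\int_0^\infty\frac{Ur_1B_\pm}{z+c}dz
&=\frac{p_\mp\big[c(f_\pm(c)-1)-c_1(p_\pm-1)\big]-c_1p_\pm\big[f_\mp(c)-p_\mp\big]}{c-c_1}\\
&=B_\pm(c)-p_\mp ,
\end{align*}
and \eqref{Lax} follows by uniqueness. From \eqref{Lax},
$$
(c_1+c_2)\,p_+f_-(c_2)=c_1p_-\tilde f_+(c_2)+c_2p_+\tilde f_-(c_2).
$$
Multiply by $D(U)D(-U)$ and apply \eqref{rank1} to both $U$ and $Ur_1$. \QED

\noindent\emph{Proof of Theorem \ref{qP}:}
Let $\epsilon:=i/(2\fb)$, so that $d\mapsto d\pm\epsilon$ corresponds to $m\mapsto\e^{\pm2\pi i}m$. By \eqref{Fad},
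$$
W(x+\epsilon)=-i\,\frac{\e^{2\pi x/\fb}+i}{\e^{2\pi x/\fb}-i}\,W(x-\epsilon).
$$
With $z=\e^{2\pi x/\fb}$, take
$$
U=\lambda V_d(x-\epsilon),\quad\lambda=-\kappa\e^{-\pi\fb d},\qquad c_1=-i\e^{-2\pi d/\fb},\quad c_2=-i\e^{2\pi d/\fb}.
$$
Then
$$
Ur_1=i\lambda V_{d+\epsilon}(x),\qquad Ur_2=i\lambda V_{d-\epsilon}(x),\qquad Ur_1r_2=-\lambda V_d(x+\epsilon).
$$
All these shifts stay within the strip where $W$ is holomorphic. By Cauchy's theorem, shifting all the variables $x_j$ in \eqref{DU} simultaneously does not change the integrals. So \eqref{XiF0} gives
$$
D(Ur_1r_2)=D(-U)=\Xi(\kappa,m),\qquad D(-Ur_1r_2)=D(U)=\Xi(-\kappa,m),
$$
$$
D(Ur_1)=\Xi(\kappa,\e^{2\pi i}m),\qquad D(-Ur_2)=\Xi(\kappa,\e^{-2\pi i}m).
$$
Since $c_2/c_1=m^{\pi/\hbar}$, Lemma \ref{Fay} is \eqref{bil}. \QED

\section{Concluding remarks}

Theorem \ref{main} establishes the correspondence of \cite{GHM} for local $\P^2$ at $\hbar=2\pi$ as an exact identity, with the predicted constant. The formula \eqref{T} also describes the disc $|\kappa|\le3$, where the large radius series do not apply. The integral \eqref{h} and the mirror curve make sense for every toric del Pezzo surface, and we expect a similar formula in those cases. We have not carried out the extension.

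For other values of $\hbar$ the weight $V$ is in general not rational, and the jump can no longer be diagonalized on an elliptic curve. The general conjecture is therefore not settled here. For local $\P^1\times\P^1$, Theorem \ref{qP} supplies the equation that the conjectured expression must satisfy. A full proof would still have to identify the monodromy data and the normalization of this solution with the Nekrasov--Shatashvili periods and free energy.

\appendix
\section{Weierstrass functions and the periods of the mirror curve}\label{AP}

The general formulas below are classical \cite{DLMF,Fr}. We use
$$\vartheta_3(v|\tau)=\sum_{n\in\Z}\e^{\pi i\tau n^2+2\pi inv}$$
and the odd function $\vartheta_1$ with the same normalization of $v$. The Dedekind function is $\eta(\tau)$. For a period $a$, let $\eta_a:=\zeta(u+a)-\zeta(u)$. The symbol $\zeta(3)$ always refers to Riemann's function. For a basis $a,b$ with $\tau=b/a$ in the upper half plane, Legendre's relation is $\eta_ab-\eta_ba=2\pi i$, and
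\begin{equation}\label{sig}
\sigma(u)=\frac{a\,\e^{\eta_au^2/(2a)}}{2\pi\eta(\tau)^3}\,\vartheta_1\Big(\frac ua\Big|\tau\Big),\qquad\eta(\tau)^{24}=\Big(\frac a{2\pi}\Big)^{12}(g_2^3-27g_3^2),
\end{equation}
\begin{equation}\label{shift}
\vartheta_1(v-\tau)=-\e^{\pi i(2v-\tau)}\vartheta_1(v),\qquad\vartheta_1\Big(v-\frac12-\frac\tau2\Big)=-\e^{\pi i(v-\tau/4)}\vartheta_3(v).
\end{equation}
We also use $\sigma(u\pm a)=-\sigma(u)\e^{\pm\eta_a(u\pm a/2)}$ and
\begin{equation}\label{dup}
\sigma(2u)=-\wp_u(u)\sigma(u)^4,\qquad\big(2\zeta(u)-\zeta(2u)\big)^2=2\wp(u)+\wp(2u),
\end{equation}
\begin{equation}\label{heat}
\sigma_{uu}=12g_3\,\partial_{g_2}\sigma+\frac23g_2^2\,\partial_{g_3}\sigma-\frac1{12}g_2u^2\sigma .
\end{equation}

In a family with discriminant $\Delta$, put $\delta:=3g_3g_2'-2g_2g_3'$. The periods then satisfy
$$
\Delta a'=-\frac{\Delta'}{12}a+\frac{3\delta}2\eta_a,\qquad\Delta\eta_a'=-\frac{g_2\delta}8a+\frac{\Delta'}{12}\eta_a .
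$$
For the family \eqref{g23} one finds $\delta=6$. Together with Legendre's relation this gives
\begin{equation}\label{PF}
\eta_a=\frac19\Big(\Delta a'+\frac{\kappa^2}4a\Big),\qquad(\Delta a')'+\kappa a=0,\qquad\Delta(ab'-a'b)=-18\pi i .
\end{equation}

Near a cusp, $\e^{2\pi i\tau}=j^{-1}+O(j^{-2})$ is a real power series in $j^{-1}=\Delta/(12g_2)^3$. Moreover $(2\pi/a)^2$ equals $18g_3/g_2$ times a real power series in $j^{-1}$ with constant term one. We need three special points.

\begin{itemize}
\item At $\kappa=\infty$ we have $j\sim\kappa^9$ and $(2\pi/a)^2\sim-\kappa^2$. By \eqref{PF} we may take $a=2\pi i\varpi$ and $\tau=\frac{9i\mu}{2\pi}+O(\kappa^{-3})$. The error term is holomorphic on $|\kappa|>3$ and purely imaginary for real $\kappa$. Since $a$ is a primitive period, $\varpi$ does not vanish on $|\kappa|>3$.
\item At $\kappa=3$ we have $g_2=3/4$ and $g_3=1/8$. There is a basis for which $a$ and $\e^{2\pi i\tau}$ are holomorphic near $3$, real for real $\kappa$, and
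\begin{equation}\label{coni}
a(3)=\frac{2\pi}{\sqrt3},\qquad\e^{2\pi i\tau}=\frac{\kappa-3}{27}\big(1+O(\kappa-3)\big).
\end{equation}
\item At $\kappa=0$ the lattice is equianharmonic:
\begin{equation}\label{equi}
\Lambda_0=a_0(\Z+\omega\Z),\qquad a_0=\frac{\Gamma(1/3)^3}{2\pi i},\qquad\eta_0:=\eta_{a_0}=\frac{2\pi}{\sqrt3\,a_0}.
\end{equation}
\end{itemize}

\begin{thebibliography}{99}
\bibitem{BS} M. Bershtein and A. Shchechkin, $q$-deformed Painlev\'e $\tau$ function and $q$-deformed conformal blocks, J. Phys. A 50 (2017).
\bibitem{BC} M. Bertola and M. Cafasso, Fredholm determinants and pole-free solutions to the noncommutative Painlev\'e II equation, Comm. Math. Phys. 309 (2012).
\bibitem{BGT1} G. Bonelli, A. Grassi and A. Tanzini, Seiberg--Witten theory as a Fermi gas, Lett. Math. Phys. 107 (2017).
\bibitem{BGT2} G. Bonelli, A. Grassi and A. Tanzini, Quantum curves and $q$-deformed Painlev\'e equations, Lett. Math. Phys. 109 (2019).
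\bibitem{CdlI} M. Cafasso and M. D. de la Iglesia, Non-commutative Painlev\'e equations and Hermite-type matrix orthogonal polynomials, Comm. Math. Phys. 326 (2014).
\bibitem{DKS} C. F. Doran, M. Kerr and S. Sinha Babu, $K_2$ and quantum curves, arXiv:2110.08482.
\bibitem{Fr} R. Fricke, \emph{Die elliptischen Funktionen und ihre Anwendungen I}, Teubner, 1916.
\bibitem{GHM} A. Grassi, Y. Hatsuda and M. Mari\~no, Topological strings from quantum mechanics, Ann. Henri Poincar\'e 17 (2016).
\bibitem{GHM2} A. Grassi, Y. Hatsuda and M. Mari\~no, Quantization conditions and functional equations in ABJ(M) theories, J. Phys. A 49 (2016).
\bibitem{Hi} R. Hirota, Nonlinear partial difference equations III; discrete sine-Gordon equation, J. Phys. Soc. Japan 43 (1977).
\bibitem{IIKS} A. R. Its, A. G. Izergin, V. E. Korepin and N. A. Slavnov, Differential equations for quantum correlation functions, Internat. J. Modern Phys. B 4 (1990).
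\bibitem{KM} R. Kashaev and M. Mari\~no, Operators from mirror curves and the quantum dilogarithm, Comm. Math. Phys. 346 (2016).
\bibitem{KMZ} R. Kashaev, M. Mari\~no and S. Zakany, Matrix models from operators and topological strings, 2, Ann. Henri Poincar\'e 17 (2016).
\bibitem{KS} R. Kashaev and S. Sergeev, On the spectrum of the local $\P^2$ mirror curve, Ann. Henri Poincar\'e 21 (2020).
\bibitem{KL} D. S. Kubert and S. Lang, \emph{Modular Units}, Springer, 1981.
\bibitem{LST} A. Laptev, L. Schimmer and L. A. Takhtajan, Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves, Geom. Funct. Anal. 26 (2016).
\bibitem{MZ} M. Mari\~no and S. Zakany, Wavefunctions, integrability, and open strings, J. High Energy Phys. (2019).
\bibitem{Mu} N. I. Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapters 20 and 23.
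\bibitem{OZ} K. Okuyama and S. Zakany, TBA-like integral equations from quantized mirror curves, J. High Energy Phys. (2016).
\bibitem{TW} C. A. Tracy and H. Widom, Fredholm determinants and the mKdV/sinh-Gordon hierarchies, Comm. Math. Phys. 179 (1996).
\bibitem{Zv} E. I. Zverovich, Boundary value problems in the theory of analytic functions in H\"older classes on Riemann surfaces, Russian Math. Surveys 26 (1971).
\end{thebibliography}

\end{document}
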